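\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\curv}{\operatorname{curv}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hd}[1]{\medskip\noindent\textbf{#1}}
\newcommand{\pf}{\smallskip\noindent\textit{Proof. }}
\newcommand{\eop}{\hfill$\square$}

\title{Overtwisted Immersions in Riemannian Manifolds\\ and Cycles with Small Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Every immersion of a closed $m$-manifold in a Riemannian $(m+k)$-manifold, $k\ge1$, is regularly homotopic, within any small distance $\delta$, to an immersion with curvature at most $C(1+m/k)^C/\delta$, where $C$ is universal. Some power of $m/k$ is necessary. The earlier bound in this generality was exponential in $m$.

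Consequently, in a complete manifold with $|\mathrm{sect}|\le1$, of any dimension and injectivity radius, every $m$-dimensional homology class has a non-zero multiple represented by an immersed manifold with curvature at most $Cm^6$. This gives the polynomial bound asked for by Gromov.
\end{abstract}

\tableofcontents

\section{Introduction}

\textbf{The curvature} $\curv(f)$ of a smooth immersion $f$ of a manifold $X$ in a Riemannian manifold $Y$ is the supremum of $|\mathrm{II}(v,v)|$ over the unit vectors $v$ tangent to the immersed manifold. A \textbf{$\delta$-regular homotopy} is a homotopy through immersions which keeps each point within distance $\delta$ of its initial position.

\hd{Curvature Reduction Problem.} Let $m=\dim X$ and $k=\dim Y-m\ge1$. For which $K=K(m,k)$ can every immersion be brought by a $\delta$-regular homotopy to one with curvature at most $K/\delta$?

\hd{Earlier Results.} Gromov [Gr2022] discovered that such bounds exist, however complicated $X$ and $f$ are. His estimates, up to constant factors, are the following.
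\begin{itemize}
\item $K\le m^{3/2}$ if $Y$ is a Euclidean space (1.1.G there).
\item $K\le100^m$ for a general $Y$ (4.3.C).
\item For $k\ge3m$, maps to $\R^{m+k}$ are approximated by immersions with $K\le1+m/\sqrt k$ (1.1.A, 1.1.B). This is bounded once $k$ is of order $m^2$.
\item Tori require $K\ge\sqrt{m/k}$, and $K\ge m$ if $k=1$ (section 5).
\end{itemize}
Sharp constants in unrestricted codimension are studied in [Pet2023] and [CL2026]. The lectures [Gr2025] leave open the case where $k$ is comparable with $m$.

\hd{Conventions.} All maps are smooth. The letters $C,c$ denote positive universal constants, which may change from line to line, and $C_\eps$ depends only on $\eps\in(0,1]$. \emph{None of them depends on any dimension.} The norm of a multilinear map is its supremum on unit vectors.

\subsection{Regular Homotopies with Controlled Curvature}

Let $Y$ be complete, with $|\mathrm{sect}(Y)|\le\kappa^2$. Call $\delta>0$ \emph{$m$-admissible} if
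$$\kappa\delta\le c_0m^{-4},\qquad\text{or if}\qquad \kappa\delta\le c_0\ \text{ and }\ \|\nabla \mathrm{Rm}_Y\|\le\kappa^3,$$
where $c_0$ is a small universal constant.

\hd{1.1.A. Regular Homotopy Theorem.} \emph{Let $f:X^m\to Y^{m+k}$, $k\ge1$, be an immersion of a closed manifold and let $\delta$ be $m$-admissible. Then $f$ is $\delta$-regularly homotopic to an immersion $f_\delta$ with}
$$\curv(f_\delta)\le K/\delta,$$
\emph{where one may take any of the following values of $K$:}
\begin{itemize}
\item[(i)] $K=C(1+m/k)^C$;
\item[(ii)] $K=Cm^4$;
\item[(iii)] $K=C_\eps m^{3/2+\eps}$, \emph{if $f$ has a nowhere zero normal field.}
\end{itemize}

Together with the example of tori (see 7.A), this places the optimal $K(m,k)$ between two powers of $1+m/k$. In particular, if $k\ge m/100$, one universal bound serves all regular homotopy classes in all ambient manifolds. For cooriented hypersurfaces, (iii) gives in every $Y$ the exponent which Gromov has in $\R^{m+1}$, up to $\eps$.

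\subsection{Cycles and Families}

In section 6.4 of [Gr2022], Gromov asks whether all classes in $H_m(Y)$ have non-zero multiples realized by immersed manifolds with curvature at most $100m^{100}(\kappa+1/r)$, where $r$ is the injectivity radius. We obtain a bound of this kind without the term $1/r$, though with an unspecified universal factor.

\hd{1.2.A. Cycle Theorem.} \emph{Let $Y^N$ be complete with $|\mathrm{sect}(Y)|\le\kappa^2$, $\kappa>0$, and let $1\le m<N$. Every class in $H_m(Y;\mathbb Z)$ has a non-zero multiple represented by an immersion $f$ of a closed oriented manifold with}
$$\curv(f)\le Cm^6\kappa.$$
\emph{If also $\|\nabla\mathrm{Rm}_Y\|\le\kappa^3$, one can have $\curv(f)\le C\big(\frac N{N-m}\big)^C\kappa$.}

\hd{1.2.B. Parametric Theorem.} \emph{Let $Y^N$ admit a nowhere zero vector field and let $\delta$ be $N$-admissible. Let $X$ be closed, $\dim X<N$, and let $f_p:X\to Y$ be a family of immersions parametrized by a compact manifold $P$, possibly with boundary. Then this family is $\delta$-regularly homotopic to a family with curvatures at most $CN^4/\delta$, whatever the dimension of $P$.}

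\medskip
A family in the unit ball can be shrunk to the ball of radius $1/2$, and then 1.2.B applies with $\delta=1/3$. So every homology class of the space of immersions $X\to B^N(1)$ is carried by the sublevel $\{\curv\le CN^4\}$. Thus the homological Morse spectrum of the curvature, the subject of Problem B in section 5.6 of [Gr2022], lies in $[0,CN^4]$.

\subsection{Remarks, Credits and the Plan of the Paper}

The general scheme is Gromov's: fold the manifold into a band, then roll the band into a ball. In a Riemannian manifold there are no homotheties, the normal bundle may have no sections to fold along, and the tangent bundle may have no frames to roll with. For (i) one must also treat many directions at once, at a cost independent of their number.

In section 2 we immerse $\R^j$ in a ball of dimension $Cj$ with uniformly bounded derivatives. We start from a random projection of the Gaussian feature map, a standard tool in dimension reduction (compare [BRS2011]). Its defects are organized by the ``islands'' of G\'acs, in the form given in [DRS2012].

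In section 3 we construct corrugations with values in twisted bundles. The normal twist and its tangential correction go back to Nash and Kuiper [N1954], [Ku1955].

In section 4 we roll bands in vector bundles. Part (b) of 4.B is a version of the torus-by-torus construction of [Gr2022].

In section 5 homotheties are replaced by immersions with slow and fast variables. In section 6 we return to $Y$ and prove the theorems. Section 7 recalls the lower bounds and says what remains open.

\section{Gaussian Maps and Islands of Defects}

\hd{2.A. Bounded Immersion Proposition.} \emph{There is a universal integer $C_1$ such that for every $j$ there is a map $G:\R^j\to\R^{C_1j}$ with}
$$|dG(v)|\ge|v|,\qquad \|d^iG\|\le C\quad(0\le i\le3).$$

A random map has such properties on a ball of bounded radius. On large balls it has defects, which we remove scale by scale.

Let $r_l=10^{6l}r_0$, where the universal constant $r_0\ge10$ is fixed in the next lemma. An \emph{archipelago of height $l$} is a union of closed balls in $\R^j$ of radii $4r_i$, $0\le i<l$, in which the centers of distinct balls of the same radius $4r_i$ are more than $r_{i+1}/10$ apart. It is a closed set. The \emph{transition set} of a function $\chi$ consists of the points near which $\chi$ is neither identically $0$ nor identically $1$.

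\hd{2.B. Cut-off Lemma.} \emph{Let $\Omega,\Omega'$ be archipelagos of height $l$ and let $o\in\R^j$. There is a function $\chi:\R^j\to[0,1]$, equal to $1$ on $B(o,2r_l)$ and supported in the interior of $B(o,4r_l)$, whose transition set misses $\Omega\cup\Omega'$ and which has $\|d^i\chi\|\le1/8$ for $i=1,2,3$.}

\pf Let $\mathcal F_{2i}$ consist of the balls of $\Omega$ of radius $4r_i$. Let $\mathcal F_{2i+1}$ consist of the balls of $\Omega'$ of radius $4r_i$, each enlarged $1000$ times. The balls of $\mathcal F_t$ have radius $\rho_t=4\cdot10^{3t}r_0$, and their centers are more than $25\rho_t$ apart.

Start with a radial $\chi$ equal to $1$ on $B(o,2r_l)$ and to $0$ off $B(o,3r_l)$. For $t=2l-1,\dots,0$ in turn, take all $B\in\mathcal F_t$ such that $2B$ meets the current transition set. For each of them multiply $1-\chi$ by a radial function equal to $0$ on $2B$ and to $1$ off $3B$.

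After step $t$ the transition set misses the interior of $2B$ for every $B\in\mathcal F_t$, and it lies within $5\rho_t$ of the previous one. Since $5\sum_{s<t}\rho_s<\rho_t$, it never reaches $B$ again. Since $5\sum_{t<2l}\rho_t<r_l$, the support is as required.

Near each point, the final $1-\chi$ is the product of the initial function and at most one factor for each $t$. These take values in $[0,1]$, and their first three derivatives are bounded by $C/r_l$ and $C/\rho_t$ respectively. Hence $\|d^i\chi\|\le C/r_0$, and we fix $r_0$ large. \eop

\hd{2.C. Random Maps.} Let $\mathsf k$ be a map from $\R^j$ to a Hilbert space with $\langle\mathsf k(a),\mathsf k(b)\rangle=e^{-|a-b|^2/2}$, and put
$$J(a)=\{\partial_v^i\mathsf k(a):\ |v|=1,\ 0\le i\le3\}.$$
For $i=0,1,2,3$ these vectors have norms $1,1,\sqrt3,\sqrt{15}$. Differentiation of the kernel gives
\begin{equation}\label{decay}
|\langle\xi,\xi'\rangle|\le Ce^{-|a-a'|^2/4}\qquad(\xi\in J(a),\ \xi'\in J(a')).
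\end{equation}
Let $\Pi=q^{-1/2}(\gamma_1,\dots,\gamma_q)$, where the $\gamma_i$ are independent standard Gaussian linear functionals on the Hilbert space. The map $\Pi\mathsf k:\R^j\to\R^q$ is almost surely smooth, with derivatives $\Pi\partial_v^i\mathsf k$. The matrix deviation inequality [V2018, 9.1.1] says that, for every bounded set $S$,
$$\mathbb E\sup_{\xi\in S}\big||\Pi\xi|-|\xi|\big|\le Cq^{-1/2}\,\mathbb E\sup_{\xi\in S}|\gamma_1(\xi)|.$$
For $D\ge1$ let $S_D$ consist of the vectors $\xi$ and $\xi\pm\xi'$ with $\xi,\xi'\in\bigcup_{|a|\le D}J(a)$. This set is bounded, and for $\eps\le1$ it is covered by $(CD/\eps)^{4j}$ balls of radius $\eps$. So Dudley's entropy bound [V2018, 8.1.3] gives
\begin{equation}\label{dev}
\mathbb E\sup_{\xi\in S_D}\big||\Pi\xi|-|\xi|\big|\le C\sqrt{j\log(2D)/q}.
\end{equation}

Call a map $g:\R^j\to\R^q$ \emph{good at $a$} if $|\partial_v^ig(a)|$ differs from $|\partial_v^i\mathsf k(a)|$ by less than $1/4$ for all unit $v$ and all $i\le3$. At such a point $|g|\le5/4$, $|dg(v)|\ge\frac34|v|$ and $\|d^ig\|\le C$. Let $\Sigma_0(g)$ be the set where $g$ is not good, and define
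$$\Sigma_{l+1}(g)=\{a\in\Sigma_l(g):\ r_l<|a-a'|\le r_{l+1}/10\ \text{ for some }a'\in\Sigma_l(g)\}.$$

\hd{2.D. Island Lemma.} \emph{If $q\ge Cj$, then for every $l\ge0$ there is a map $g:\R^j\to\R^q$ such that $\Sigma_l(g)$ misses $B(0,r_{l+1})$.}

\pf Take $g=\Pi\mathsf k$. To each $a\in\Sigma_l$ attach a list of $2^l$ points of $\Sigma_0$ which starts with $a$. The list of level $0$ is $(a)$. The list of level $i+1$ joins the lists of level $i$ for $a$ and for a point $a'$ as in the definition of $\Sigma_{i+1}$. By induction, a list of level $i$ lies within $r_i/8$ of its first point. So the two halves of a list of level $i+1$ are at least $3r_i/4$ apart.

Move every point by at most $1$ to a fixed maximal $1$-separated net. A ball of radius $\rho\ge1$ contains at most $(3\rho)^j$ points of this net. So the number $N_i$ of possible rounded lists with a given first point satisfies $N_0=1$ and $N_{i+1}\le(3r_{i+1})^jN_i^2$. Since $\sum2^{-i}\log r_i<\infty$, at most $C^{jp}$ rounded lists, $p=2^l$, can come from points of $B(0,r_{l+1})$.

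Fix one of them, $(a_1,\dots,a_p)$. Let $F_s$ be the supremum of $\big||\Pi\xi|-|\xi|\big|$ over $\xi\in J(a)$, $|a-a_s|\le1$. If this list occurs, then $\sum F_s\ge p/4$. On the other hand, $\mathbb E\sum F_s\le p/8$ by (\ref{dev}).

Seen from any $a_s$, the other points fall into groups of $2^i$ points at distance at least $r_i/2$, $i<l$. By (\ref{decay}), any choice of one vector $\xi_s$ from each of the $p$ suprema has a Gram matrix of norm at most $C$. Therefore $\sum F_s$ is a $C\sqrt{p/q}$-Lipschitz function of the underlying standard Gaussian variables. Gaussian concentration gives
$$\mathbb P\Big(\sum F_s\ge p/4\Big)\le e^{-cpq}.$$
Finally, $C^{jp}e^{-cpq}<1$ when $q/j$ exceeds a universal constant. \eop

\hd{Proof of 2.A.} Fix $q=Cj$ as in 2.D. We prove the following by induction on $l$.

\smallskip
\emph{For every $g:\R^j\to\R^q$ there are an archipelago $\Omega_l(g)\supset\Sigma_0(g)\setminus\Sigma_l(g)$ of height $l$ and a map $g_l:\R^j\to\R^q\oplus\R^q$, equal to $(g,0)$ off $\Omega_l(g)$, which satisfies, at all points outside $\Sigma_l(g)$,}
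\begin{equation}\label{fine}
|dg_l(v)|\ge|v|/2,\qquad\|d^ig_l\|\le C_*\quad(i\le3).
\end{equation}
Here $C_*$ is universal; in particular it does not depend on $l$.

For $l=0$ take $g_0=(g,0)$. For the inductive step choose a maximal set $O\subset\Sigma_l(g)\setminus\Sigma_{l+1}(g)$ with mutual distances greater than $r_l$. For $o\in O$, all points of $\Sigma_l(g)$ within $r_{l+1}/10$ of $o$ lie in $B(o,r_l)$. So adding the balls $B(o,4r_l)$ to $\Omega_l(g)$ gives an archipelago $\Omega_{l+1}(g)$ which contains $\Sigma_0(g)\setminus\Sigma_{l+1}(g)$.

For each $o\in O$, a translate of the map from 2.D is a map $g'$ such that $\Sigma_l(g')$ misses $B(o,4r_l)$. Take $\chi$ from 2.B for $\Omega_l(g)$ and $\Omega_l(g')$, and let $\alpha=\pi\chi/2$. On $B(o,4r_l)$ put
$$g_{l+1}=\cos\alpha\cdot g_l+\sin\alpha\cdot\iota g'_l,$$
where $\iota$ exchanges the two copies of $\R^q$. Elsewhere put $g_{l+1}=g_l$.

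Consider a point of $B(o,4r_l)$. If $\chi\equiv1$ near it, then (\ref{fine}) holds by induction for $g'$. If $\chi\equiv0$ near it, then the point is not in $\Sigma_l(g)$, and (\ref{fine}) holds by induction for $g$. Otherwise it lies outside $B(o,r_l)$ and outside both archipelagos. Then $g$ and $g'$ are both good at this point, and near it
$$g_{l+1}=(\cos\alpha\cdot g,\ \sin\alpha\cdot g').$$
This gives $|dg_{l+1}(v)|\ge(\frac34-\frac54\cdot\frac\pi{16})|v|\ge|v|/2$. It also gives a universal bound on the derivatives, which defines $C_*$. The induction is complete.

By 2.D we now have maps satisfying (\ref{fine}) on arbitrarily large balls. A subsequence converges in $C^2_{loc}$ to a map with Lipschitz second derivative. Convolve the limit with a sufficiently narrow kernel and multiply it by $4$. \eop

\section{Stretching in Twisted Normal Bundles}

\hd{Stretching Pairs.} Let $V,V'$ be Euclidean spaces. Two maps $g:V\to V'$ and $w:V\to V$ form a \emph{stretching pair} if, at all points,
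\begin{equation}\label{pair}
|dg(v)|^2+2\langle dw(v),v\rangle\ge|v|^2.
\end{equation}
For instance, $(G,0)$ is such a pair, and so is its restriction to any linear subspace.

Let $\nu$ be a Euclidean vector bundle over a compact manifold $Z$. A \emph{$j$-stretcher of size $(a,b)$} in $\nu$, where $a,b\ge1$, is a smooth family of stretching pairs $g_z:\R^j\to\nu_z$, $w_z:\R^j\to\R^j$ with
$$|g_z|+|w_z|\le a,\qquad\|d^2g_z\|+\|d^2w_z\|\le b.$$
We also require all derivatives of order at most $2$ on $Z\times\R^j$ to be bounded, with no control on these bounds. Stretchers can be pulled back under maps of the bases.

\hd{3.A. One Direction.} \emph{If $\nu$ has $M$ sections without common zeros, then it has a $2\pi$-periodic $1$-stretcher of size $(6,4M^2)$.}

\pf Normalize the sections so that $\sum|B_i|^2=1$, and put
$$g_z(y)=\sqrt2\sum_{i=1}^M\frac{\sin iy}{i}B_i(z),\qquad w_z(y)=\frac12\int_0^y\big(1-|g_z'|^2\big).$$
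The mean of $|g_z'|^2$ is $1$, so $w_z$ is periodic, and (\ref{pair}) is an equality. We have $|g_z|\le2$, $|w_z|\le\pi$, $|g_z'|\le\sqrt{2M}$, $|g_z''|\le\sqrt2M^{3/2}$ and $|w_z''|\le2M^2$. \eop

\hd{3.B. Many Directions.} \emph{Let $\nu$ have rank $k$, let $\dim Z=m$ and put $\lambda=1+m/k$. If $1\le j\le ck/\lambda^3$, then $\nu$ has a $j$-stretcher of size $(C\lambda^2,C\lambda^2)$.}

\pf Put $q=\lfloor k/2\rfloor$ and $r=\lceil2\lambda\rceil$.

\smallskip
\textbf{Step 1. \emph{A frame with a small defect.}} For a generic bundle map $B:Z\times\R^q\to\nu$, the locus where the kernel has dimension $i$ has codimension $i(k-q+i)\ge ik/2$. So all kernels have dimension at most $r$. By compactness there is $\sigma>0$ such that every $B_z^*B_z$ has at most $r$ eigenvalues below $\sigma$.

Replace $B$ by $B\,h(B^*B)$, where $h$ is smooth and $th(t)^2\le1$, with equality for $t\ge\sigma$. Now $\|B_z\|\le1$, and for each $z$ there is a subspace $Q\subset\R^q$ with
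\begin{equation}\label{defect}
\dim Q\le r,\qquad|B_z\xi|\ge\dist(\xi,Q)\quad\text{for all }\xi\in\R^q.
\end{equation}

\textbf{Step 2. \emph{A map with almost orthogonal tangent spaces.}} Let $\eps=1/(100r)$. Take $\rho=Cr$ so large that the right side of (\ref{decay}) is at most $\eps$ when $|a-a'|\ge\rho/2$, and put $\Delta=10r\rho$.

For $\mu=c/\Delta$, the map $F(y)=G(\mu y)/\mu$ satisfies $|F|\le C\Delta$, $|v|\le|dF(v)|\le C|v|$ and $\|d^2F\|\le1/\Delta$. Hence $|F(y)-F(y')|\ge|y-y'|/2$ whenever $|y-y'|\le\Delta$.

Apply (\ref{dev}) in dimension $C_1j$ with $D=C\Delta$. The hypothesis on $j$ gives $q\ge C\eps^{-2}j\log(2D)$. So some $\Pi$ changes all norms on $S_D$ by at most $\eps$. The map $g=\Pi\mathsf k\circ F:\R^j\to\R^q$ then has $\|d^ig\|\le C$ for $i\le2$ and $|dg(v)|\ge|v|/2$. By polarization, unit vectors $\tau\in\operatorname{im}dg_y$ and $\tau'\in\operatorname{im}dg_{y'}$ satisfy
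\begin{equation}\label{orth}
|\langle\tau,\tau'\rangle|\le5\eps=\frac1{20r}\qquad\text{if }\rho\le|y-y'|\le\Delta.
\end{equation}

\textbf{Step 3. \emph{The defect is felt only on bounded clusters.}} For $\dim Q\le r$, let $\Sigma_Q$ be the set of $y$ such that $\operatorname{im}dg_y$ contains a unit vector within $1/2$ of $Q$. Let $U$ be a component of the open $1$-neighbourhood of $\Sigma_Q$, and pick $y_U\in U\cap\Sigma_Q$. We claim that $U\subset B(y_U,4r\rho)$.

Otherwise there are points $y_i\in\Sigma_Q$, $0\le i<2r$, whose distances from $y_U$ are within $1$ of $2i\rho$. Their mutual distances lie in $[\rho,\Delta]$. By (\ref{orth}), the Gram matrix of the corresponding unit vectors has norm at most $1.1$. So the squared lengths of their projections to $Q$ add up to at most $1.1r$. But each of these $2r$ squares is at least $3/4$, a contradiction.

\smallskip
\textbf{Step 4. \emph{Tangential correction.}} The Lasry--Lions regularization [LL1986] approximates a bounded $1$-Lipschitz function on a Hilbert space within $1/10$ by a $1$-Lipschitz function with $C$-Lipschitz gradient. Apply it to $\min(1,\dist(\cdot,\Sigma_Q))$, mollify, and compose with a function of one variable. This gives a function $\chi$, equal to $1$ near $\Sigma_Q$ and supported in its $\frac12$-neighbourhood, with $\|d^i\chi\|\le C$ for $i\le2$.

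Put $w_Q(y)=\chi(y)(y-y_U)$ on each $U$, and $w_Q=0$ elsewhere. Then $\|d^iw_Q\|\le Cr^2$ for $i\le2$, and $dw_Q=\id$ on $\Sigma_Q$. Off $\Sigma_Q$ we have $\dist(dg(v),Q)\ge|v|/4$. Therefore, for $\eta=c/r^2$, everywhere
$$\dist(dg(v),Q)^2+2\eta\langle dw_Q(v),v\rangle\ge2\eta|v|^2.$$
By (\ref{defect}) and the boundedness of $dg$, every point of $Z$ has a neighbourhood on which, for one fixed $Q$,
$$|B_z\,dg(v)|^2+2\eta\langle dw_Q(v),v\rangle\ge\eta|v|^2.$$
This inequality is convex in $w_Q$. So we combine finitely many $w_Q$ by a partition of unity on $Z$ to get $w_z$, and we put $g_z=\eta^{-1/2}B_zg$. \eop

\section{Rolling Bands in Vector Bundles}

Call a map $\Phi$ between Euclidean domains \emph{$L$-tame}, $L\ge2$, if
$$L^{-1}|v|\le|d\Phi(v)|\le L|v|,\qquad\|d^2\Phi\|\le L.$$
Tameness is preserved by products with identity maps and by the rescaling $\rho\,\Phi(\cdot/\rho)$, $\rho\ge1$. A composition of $t$ such maps is $L^{3t}$-tame. An $L$-tame map takes an immersion with curvature at most $1$ to one with curvature at most $2L^3$.

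\hd{4.A. Rolling Lemma.} \emph{Let $V=\R$ and $q\ge1$, or let $V$ be a linear subspace of $\R^j$ and $q\ge C_1j$. There is a smooth family of $C$-tame maps $\Phi_s:B^q(1)\times V\to\R^q\times V$, $0\le s\le1$, with $\Phi_0=\id$ and}
$$|\Phi_s(x,y)-(0,\sigma(s)y)|\le C,\qquad\text{\emph{where }}0\le\sigma\le1,\ \sigma(1)=0.$$
\emph{It depends smoothly on $V$.}

\pf By 3.A with $M=1$, or by 2.A, there is a stretching pair $g:V\to\R^q$, $w:V\to V$ whose derivatives of orders $0$ to $3$ are bounded by $C$. Let $t_0$ be a small universal constant. For $|x|\le t_0^2$ and $0\le t\le t_0$ put
$$\Psi_t(x,y)=\big(x+tg(y),\ y+t^2w(y)-t\,dg_y^*x\big).$$
These maps have bounded second derivatives, and $\|d\Psi_t-\id\|\le1/2$. In $|d\Psi_t(\xi,v)|^2$ the two terms $\pm2t\langle\xi,dg(v)\rangle$ cancel. So (\ref{pair}) gives
$$|d\Psi_{t_0}(\xi,v)|^2\ge|\xi|^2+(1+t_0^2-Ct_0^3)|v|^2\ge|\xi|^2+(1+t_0^2/2)|v|^2.$$
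Hence $|d\Psi_{t_0}(\xi,v)|-|v|\ge c|(\xi,v)|$, and the maps $\Psi_{t_0}(x,y)-(0,\tau y)$ are $C$-tame for all $\tau\in[0,1]$. Run first $t$ and then $\tau$, and rescale by $t_0^{-2}$. \eop

\medskip
Let $\pi$ be the orthogonal projection of a Euclidean space $E$ to a subspace $\R^j$. A \emph{rolling of type $(L,W,R)$}, $W\ge1$, is a smooth family of $L$-tame maps $\Phi_s$ from the band $\{|\pi y|\le1\}$ to $E$, such that
$$\Phi_0=\id,\qquad|\pi\Phi_s|\le W,\qquad|\Phi_s(y)|\le|y|+R,\qquad|\Phi_1|\le R.$$

\hd{4.B. Tower Lemma.} \emph{Let $E=\R^p\oplus D$, where $D$ is a subspace of $\R^{2d}$ and $p>2C_1d$, $p\ge2$. Let $\R^j\subset\R^p$. There are rollings, depending smoothly on $D$, with}
\begin{itemize}
\item[(a)] $L=W=R=(2p/j)^C$;
\item[(b)] $L=C_\eps$, $W=C$, $R=Cp^{3/2+\eps}$, \emph{if $j=1$.}
\end{itemize}

\pf (a) Suppose that the first $q$ coordinates are already confined to a ball of radius $\rho$; initially $q=j$ and $\rho=1$. The rescaled 4.A confines them, together with up to $\max(1,\lfloor q/C_1\rfloor)$ further coordinates, to a ball of radius $C\rho$. After at most $C\log(2p/j)$ such steps all of $\R^p$ is confined. One more step, with $V=D$, confines $E$. Performing the steps one after another gives the rolling.

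(b) First apply 4.A to the coordinates $y_1,y_2$. After this $y_1$ is never changed, so $W=C$.

Suppose that $2^i$ of the other coordinates are confined to $[-w_i,w_i]$, where $w_i=C(2+\eps)^i$. Pair each of them, $a$, with a new coordinate $b$, as long as new ones remain. Put $\rho=(1+\eps)w_i$. In each of these planes, identified with $\mathbb C$, bend the strip by the maps
$$(a,b)\mapsto(a+t^{-1})e^{\sqrt{-1}\,tb}-t^{-1},\qquad0\le t\le1/\rho,$$
which extend smoothly to the identity at $t=0$. Then translate it gradually by $\rho$. All along, the image of $(a,b)$ has norm at most $|a|+|b|+\rho$. At the end it has norm at most $w_{i+1}$.

The differential of one such round has two factors. The first multiplies the \emph{new} coordinates by the numbers $1+ta\in[\eps/2,2]$, and the second is orthogonal. By induction, the composition of all rounds has its singular values in $[\eps/2,2]$. Round $i$ acts isometrically on the second derivative of the previous composition and adds at most $C/w_i$ to it. So the composition is $C_\eps$-tame at all times.

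After $\lceil\log_2p\rceil$ rounds, $y_2,\dots,y_p$ lie in a cube of half-width $Cp^{1+\eps}$, and hence in a ball of radius $Cp^{3/2+\eps}$. Finish with the rescaled 4.A for $q=p-1$ and $V=D$. \eop

\medskip
A cover of the base by trivializing sets may need as many sets as its dimension, and each of them would cost a factor. The summand $D$ allows us to use a bounded number of sets.

\hd{4.C. Bundle Rolling Lemma.} \emph{Let $E$ be a Euclidean bundle of rank $n\ge2$ over a manifold of dimension at most $n$, with a trivialized subbundle $\R^j$. The inclusion of the band $\{|\pi y|\le1\}$ in $E$ is homotopic, through fiberwise immersions, to a fiberwise $L$-tame map into the bundle of $R$-balls. One can take}
$$L=R=(2n/j)^C,\qquad\text{\emph{or, if $j=1$,}}\quad L=C_\eps,\ \ R=Cn^{3/2+\eps}.$$

\pf Put $d=\lfloor n/(4C_1)\rfloor$ and triangulate the base. For $a=1,\dots,4C_1$, take the subcomplex of the barycentric subdivision spanned by the barycenters of the simplices with dimension in $[(a-1)(d+1),\,a(d+1))$. It has dimension at most $d$, and its open star $U_a$ deformation retracts to it. The sets $U_a$ cover the base.

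Over $U_a$, the complement of $\R^j$ in $E$ splits into a trivial bundle and a bundle $D$ of rank at most $d$, and $D$ embeds isometrically in the trivial bundle $\R^{2d}$. Since $n-d>2C_1d$, lemma 4.B gives a smooth family of rollings $\Phi^a_s$ over $U_a$, of some type $(L',W,R')$.

Choose functions $s_a$ with values in $[0,1]$ and supports in $U_a$, such that at each point one of them equals $1$. On the fiber over $z$ compose, in the order $a=1,2,\dots$, the maps
$$y\mapsto W^{a-1}\,\Phi^a_{s\,s_a(z)}(W^{1-a}y),$$
understood as the identity off $U_a$. The $a$-th map takes the band of width $W^{a-1}$ to the band of width $W^a$, so the composition is defined. It is $(L')^{12C_1}$-tame.

At $s=1$ one of the factors has its image in the ball of radius $W^{4C_1}R'$, and each later factor increases norms by at most this amount. Since $C_1$ is universal, the bounds follow. \eop

\section{Two-Scale Immersions}

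Let $Z=X\times P$, where $P$ is a point except in 1.2.B, and let $T\to Z$ be the bundle of vectors tangent to $X$. Let $A:T\to E$ be an injective map to a Euclidean bundle of greater rank. Fix an immersion $u:X\to\R^\ell$, and let $\T=(\R/2\pi\mathbb Z)^\ell$.

A \textbf{profile} is a smooth map $\psi(z,\theta)\in E_z$ defined on $Z\times\T$. Its \emph{leaves} are the maps
$$T_z\to E_z,\qquad v\mapsto\psi(z,\theta+du(v)),$$
and $\partial\psi(z,\theta):T_z\to E_z$ denotes the differential of such a leaf at $0$. A profile is \emph{immersive} if $\partial\psi$ is everywhere injective. Its \emph{curvature} is then the supremum of the Euclidean curvatures of its leaves. Unlike an immersion in $Y$, a profile can be multiplied by a large number.

\hd{Corrugation Inequality.} Let $S:T_z\to E_z$ be a linear injection and let $\Xi:T_z\to\R^j$ be linear. Define $\Xi^\sharp:\R^j\to\operatorname{im}S$ by $\langle\Xi^\sharp y,Sv\rangle=\langle y,\Xi v\rangle$. Let $(g,w)$ be a stretching pair on $\R^j$, where $g$ takes values in $(\operatorname{im}S)^\perp$. Then (\ref{pair}) shows that the map
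$$\Gamma_t(v)=Sv+t\,g(y_0+\Xi v)+t^2\,\Xi^\sharp w(y_0+\Xi v)$$
satisfies
\begin{equation}\label{corr}
|d\Gamma_t(v)|^2\ge|Sv|^2+t^2|\Xi v|^2.
\end{equation}

\hd{5.A. Initial Profile.} \emph{There is a path of profiles $\psi_s$, with $\psi_0=0$, such that $A+\partial\psi_s$ and $tA+\partial\psi_1$ are injective for all $s,t\in[0,1]$.}

\pf Start from $\psi=0$ and make one step for each $i=1,\dots,\ell$. Let $S=A+\partial\psi$ and $\Xi=du_i$. By 3.A, the bundle $(\operatorname{im}S)^\perp$ over $Z\times\T$ has a periodic $1$-stretcher. For a large integer $\Lambda$, add to $\psi$ the profile
$$\Lambda^{-1}\big(t\,g_{z,\theta}(\Lambda\theta_i)+t^2\,\Xi^\sharp w_{z,\theta}(\Lambda\theta_i)\big),\qquad0\le t\le1.$$
This replaces $S$ by $d\Gamma_t+O(1/\Lambda)$, which is injective by (\ref{corr}). If each $\Lambda$ is large enough, then after $\ell$ steps
$$|(A+\partial\psi)v|^2\ge|Av|^2+\tfrac12|du(v)|^2>|Av|^2\qquad(v\ne0).$$
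So subtracting $(1-t)A$ preserves injectivity. \eop

\medskip
In particular, $\psi_1$ is immersive and $\partial\psi_1$ is homotopic to $A$ through injections. Hence $(\operatorname{im}\partial\psi_1)^\perp$ is isometrically isomorphic to the pullback of $\nu=(\operatorname{im}A)^\perp\subset E$. So far there is no control on the size or the curvature of $\psi_1$.

\hd{5.B. Folding Lemma.} \emph{Let $\R^j\subset E$ be a trivialized subbundle, and let $\nu$ have a $j$-stretcher of size $(a,b)$. Then $\psi_1$ is homotopic, through immersive profiles, to a profile $\psi'$ with $|\pi\psi'|\le a$ and with curvature at most $6b$.}

\pf Let $S=\partial\psi_1$ and $\Xi=\pi S$. Then $|\Xi v|\le|Sv|$, and $\Xi^\sharp$ is the orthogonal projection of $\R^j$ to $\operatorname{im}S$. Transfer the stretcher to $(\operatorname{im}S)^\perp$. Multiply $\psi_1$ by a large $\Lambda$, put $y=\Lambda\pi\psi_1(z,\theta)$, and consider the profiles
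$$\Lambda\psi_1+t\,g_{z,\theta}(y)+t^2\,\Xi^\sharp w_{z,\theta}(y)-s\,y.$$
First let $t$ go from $0$ to $1$ with $s=0$, and then let $s$ go from $0$ to $1$ with $t=1$.

Reparametrize the leaves by $v\mapsto v/\Lambda$. Their first and second derivatives at $0$ then differ from those of $\Gamma_t-s\Xi$, with $y_0=y$, by $O(1/\Lambda)$. This is uniform, because the derivatives of the stretcher are bounded.

By (\ref{corr}), along the whole path
$$|d\Gamma_t(v)-s\Xi v|\ge(\sqrt2-1)|Sv|,\qquad|d^2\Gamma_t(v,v)|\le b\,|Sv|^2.$$
Since $(\sqrt2-1)^{-2}<6$, for large $\Lambda$ all these profiles are immersive, with curvature at most $6b$. At $s=t=1$ the projection of the profile to $\R^j$ is $\pi(g+\Xi^\sharp w)$, which has norm at most $a$. \eop

\hd{5.C. Compression Corollary.} \emph{Suppose in addition that $(E,\R^j)$ is induced from a manifold of dimension at most $\operatorname{rank}E$, and let $L,R$ be given by 4.C. Then $\psi_1$ is homotopic, through immersive profiles, to a profile $\psi_*$ with $|\psi_*|\le1$ and with curvature at most}
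$$K_*=12\,ab\,L^3R.$$

\pf The profile $6b\psi'$ has curvature at most $1$ and lies in the band of width $6ab$. Compose it with the homotopy from 4.C, rescaled by $6ab$. The result has curvature at most $2L^3$ and norm at most $6abR$. Divide it by $6abR$. \eop

\section{Charts and the Proofs of the Theorems}

\subsection{Charts with Bounded Second Derivatives}

The second derivatives of the exponential map involve $\nabla\mathrm{Rm}$. When only the sectional curvature is bounded, we replace this map by a spline. The comparison of a Riemannian subdivision scheme with a linear one follows the idea of [WD2005].

\hd{6.1.A. Chart Lemma.} \emph{Let $f:Z\to Y$ be a map of a compact manifold, and let $E\subset f^*TY$ be a subbundle which embeds isometrically in the trivial bundle $\R^d$. Suppose that $\kappa\delta\le cd^{-4}$, or that $\kappa\delta\le c$ and $\|\nabla\mathrm{Rm}\|\le\kappa^3$. Then there is a smooth family of maps $\tilde e_z$ from the $\delta$-ball of $E_z$ to $T_{f(z)}Y$ such that}
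$$|\tilde e_z(y)-y|\le\delta/10,\qquad|d\tilde e_z(v)-v|\le|v|/2,$$
\emph{and such that $e_z=\exp_{f(z)}\circ\,\tilde e_z$ has $\|\nabla de_z\|\le C/\delta$.}

\pf If $\kappa=0$, take the inclusion. Otherwise rescale so that $\kappa=1$. If $\|\nabla\mathrm{Rm}\|\le1$, take the inclusion again. Indeed, differentiating the Jacobi equation gives a linear equation for $\nabla d\exp$ along radial geodesics. Its coefficients and its right side are bounded by $C$ in operator norm.

In the remaining case we work in a small ball of $T_{f(z)}Y$ with the metric pulled back by $\exp$. Such a ball is convex, and Riemannian barycenters in it exist and depend smoothly on the data [Ka1977]. If $y',y''$ lie within $\rho$ of $y$, then
\begin{equation}\label{log}
\big|\log_{y'}y''-\mathsf P(\log_yy''-\log_yy')\big|\le C\rho^2\dist(y',y''),
\end{equation}
where $\mathsf P$ is the parallel transport from $y$ to $y'$. To see this, integrate along the geodesic from $y'$ to $y''$. The differential of $\log_y$ is $C\rho^2$-close to the radial parallel transport, and the holonomies of the triangles involved are $C\rho^2$-close to the identity.

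By (\ref{log}), on a set of diameter $\rho$, barycenters agree with linear means in normal coordinates up to $C\rho^3$. A change of the center of these coordinates is a Euclidean isometry up to the same error.

\smallskip
\emph{Subdivision.} Let $\mathrm{pr}:\R^d\to E_z$ be the orthogonal projection, and put $h_l=2^{1-l}\delta$. We define points $x_l(a)$ for $a\in\mathbb Z^d$, $|a|_\infty\le2^l+3$. Put $x_0(a)=h_0\,\mathrm{pr}(a)$. Let $x_{l+1}(a)$ be the barycenter of the points $x_l(b)$ with the weights $\prod_i\mu(a_i-2b_i)$, where $\mu=\frac18(1,4,6,4,1)$ on $\{-2,\dots,2\}$.

In a Euclidean space this rule reproduces linear functions. Each new first difference is $\frac12$ times a convex combination of old first differences. Each new second difference, pure or mixed, is $\frac14$ times a convex combination of old second differences.

Let $\alpha_l$ be the largest distance between neighbours at level $l$. Let $\sigma_l$ be the largest norm of a second difference, computed in normal coordinates at one of the points involved. While $\alpha_l\le2h_l$, the points which enter one new difference form a set of diameter at most $\rho_l=Cdh_l$. Therefore
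$$\alpha_{l+1}\le\alpha_l/2+C\rho_l^3,\qquad\sigma_{l+1}\le\sigma_l/4+C\rho_l^3,$$
while $\alpha_0\le h_0+C\rho_0^3$ and $\sigma_0\le C\rho_0^3$. Induction gives, for all $l$,
$$\alpha_l\le2h_l,\qquad\sigma_l\le Cd^3\delta\,h_l^2.$$
In the linear coordinates of $T_{f(z)}Y$, step $l$ deviates from the Euclidean rule by at most $C\rho_0^2\rho_l$, again by (\ref{log}). So $|x_l(a)-h_l\,\mathrm{pr}(a)|\le Cd^3\delta^3$.

\smallskip
\emph{Interpolation.} For $|y|_\infty\le2\delta$ let $\tilde e_z(y)$ be the barycenter of the points $x_l(a)$ with the weights $\prod_i\beta(y_i/h_l-a_i)$, where $\beta$ is the cubic B-spline. For linear means, the second partial derivatives of this map would be convex combinations of the second differences divided by $h_l^2$.

By compactness of $Z$, in normal coordinates rescaled by $1/h_l$ the metric is Euclidean up to $O(h_l^2)$, with all derivatives. So passing to barycenters and to covariant derivatives costs $O(h_l)$. The constant here depends on $Y$, but it is harmless since we may take $l$ large. For such $l$,
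$$\|\nabla de_z\|\le Cd^4\delta\le1,\qquad|\tilde e_z(y)-\mathrm{pr}(y)|\le Cd^3\delta^3.$$
Taylor's formula on segments of length $\delta$, together with (\ref{log}), now gives $|d\tilde e_z(v)-v|\le C(\delta+d^3\delta^2)|v|$ on the $\delta$-ball of $E_z$. Finally, approximate this $C^2$-family by a smooth one. \eop

\subsection{From Profiles to Immersions}

Let $f:Z=X\times P\to Y$ be a family of immersions. Let $A=df|_T$, and let $E\supsetneq\operatorname{im}A$ and $\delta$ be as in 6.1.A.

\hd{6.2.A. Realization Lemma.} \emph{Suppose that $\psi_1$ is homotopic through immersive profiles to a profile $\psi_*$ with $|\psi_*|\le1$ and with curvature at most $K_*$, where $K_*\ge1$. Then $f$ is $\delta$-regularly homotopic to a family with curvatures at most $CK_*/\delta$.}

\pf For an immersive profile $\psi$ with $|\psi|\le\delta/2$ and for a small $\eta>0$, put
$$f_{\psi,\eta}(z)=e_z\big(\psi(z,u(x)/\eta)\big),\qquad z=(x,p).$$
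Use local coordinates $x=x_0+\eta v$. As $\eta\to0$, the $2$-jet of this map in $v$ approaches that of the leaf through $(z_0,u(x_0)/\eta)$ composed with $e_{z_0}$. This holds uniformly in $z_0$ and in compact families of profiles and charts.

Since $\frac14|v|\le|de_z(v)|\le2|v|$, for small $\eta$ the map $f_{\psi,\eta}$ is a family of immersions, with curvatures at most $C(\curv\psi+1/\delta)$. For $\psi=\delta\psi_*/2$ this is the required bound. We join this family to $f$ in four stages.

\smallskip
(1) Take the maps $\exp_{f(z)}\big(\eta\,\psi_s(z,u(x)/\eta)\big)$, $0\le s\le1$. After parallel transport to $f(z)$, their differentials along $X$ are $A+\partial\psi_s+O(\eta)$. These are injective by 5.A.

(2) Take the maps $\exp_{f(z)}\big(\rho\,\psi_1(z,u(x)/\eta)\big)$, $\eta\le\rho\le\rho_*$. Their differentials, multiplied by $\eta/\rho$, are $(\eta/\rho)A+\partial\psi_1+O(\rho_*)$. By 5.A these are injective if $\rho_*$ is small, independently of $\eta$.

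(3) Keeping the profile $\rho_*\psi_1$, replace $\exp$ by $\exp\circ((1-t)\id+t\tilde e_z)$, $0\le t\le1$. All these maps are immersions of the $\delta$-ball of $E_z$.

(4) Follow the homotopy of immersive profiles from $\rho_*\psi_1$ to $\delta\psi_*/2$, multiplied by a positive function of time so that the norm stays at most $\delta/2$.

\smallskip
In stages (3) and (4) the maps are immersions for small $\eta$, by the first paragraph. No point ever moves farther than $\delta$ from its initial position. \eop

\hd{6.2.B. Proof of 1.1.A.} Let $k_0=\min(k,m)$. Since $\dim X=m$, the normal bundle of $f$ contains a subbundle $\nu$ of rank $k_0$. In case (iii) take for $\nu$ the line spanned by the normal field instead, and put $k_0=1$.

The bundle $E=\operatorname{im}df\oplus\nu$ has rank $n=m+k_0\le2m$. It embeds isometrically in the trivial bundle $\R^{3m}$, so 6.1.A applies to every $m$-admissible $\delta$. It contains trivial subbundles of all ranks $j\le k_0$. By 6.2.A it remains to estimate the number $K_*=12abL^3R$ from 5.C.

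If $\nu$ has $M$ sections without common zeros, then 3.A and 4.C with $j=1$ give
\begin{equation}\label{M}
K_*\le C_\eps M^2n^{3/2+\eps}.
\end{equation}
For $M=1$ this is (iii). In general $m+1$ generic sections have no common zeros, and $\eps=1/2$ gives (ii).

For (i) put $\lambda=n/k_0\le2+m/k$ and $j=\lfloor ck_0/\lambda^3\rfloor$, with $c$ from 3.B. If $j\ge1$, then $n/j\le C\lambda^4$, and 3.B and 4.C give $K_*\le C\lambda^C$. If $j=0$, then $m\le\lambda k_0\le C\lambda^4$, and (i) follows from (ii). \eop

\hd{6.2.C. Proof of 1.2.A.} Twice any class comes from the orientation cover, so we may assume that $Y$ is oriented. The class is carried by a compact domain $Y_0$, and it is dual to an element of $H^k(Y_0,\partial Y_0)$, where $k=N-m$.

By Serre's finiteness theorem, stable cohomotopy and cohomology agree rationally. So the Pontryagin--Thom construction represents a non-zero multiple of our class by a closed submanifold $X\subset Y\times\R^l$ with trivial normal bundle.

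For the projection $f:X\to Y$ we have $f^*TY\oplus\R^l\cong TX\oplus\R^{k+l}$. Since $N>\dim X$, the summand $\R^l$ can be cancelled. By Hirsch's theorem [H1959], $f$ is then homotopic to an immersion with trivial normal bundle.

Apply 1.1.A(iii) with $\eps=1/2$ and $\delta=c_0/(\kappa m^4)$. For the second assertion apply 1.1.A(i) with $\delta=c_0/\kappa$. \eop

\hd{6.2.D. Proof of 1.2.B.} Take $E=f^*TY$, with the subbundle $\R^1$ spanned by the vector field. This pair is induced from $Y$, whose dimension equals the rank of $E$. The bundle $TY$ embeds isometrically in the trivial bundle $\R^{2N}$. So 6.1.A applies, and the projections of the $2N$ coordinate vectors to $\nu$ have no common zeros. Now 5.C gives (\ref{M}) with $M=2N$ and $n=N$. Take $\eps=1/2$ and apply 6.2.A. \eop

\section{Lower Bounds and Problems}

\hd{7.A. A Power of $m/k$ is Necessary.} We recall the argument of [Gr2022, 5.2]. Let the $m$-torus be immersed in the unit ball $B^{m+k}$ with curvature $K$; necessarily $K\ge1$. Stereographic projection gives an immersion in the unit sphere with curvature at most $CK$. By the Gauss formula, the induced scalar curvature is at least $m(m-1)-CkmK^2$. The torus has no metric of positive scalar curvature [GL1980]. Therefore
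$$K\ge c\sqrt{1+m/k}.$$
Applied to a small torus in $\R^{m+k}$ with $\delta=1/2$, this shows that the exponent in 1.1.A(i) cannot be less than $1/2$, for any way in which $m/k$ tends to infinity. For $k=1$, the band inequality [Gr2018] gives $K\ge cm$.

\hd{7.B. What Remains Open.} We have not found the optimal exponent. For cooriented hypersurfaces it lies between $1$ and $3/2$, and Gromov's $m^\beta$-problem for tori is not settled here. We also do not know whether the factor $m^6$ in 1.2.A can be replaced by a constant.

\section{References}

\noindent[BRS2011] Y. Bartal, B. Recht, L. Schulman, \emph{Dimensionality reduction: beyond the Johnson--Lindenstrauss bound}, Proc. SODA 2011.

\smallskip\noindent[CL2026] O. Chodosh, C. Li, \emph{Immersions with small normal curvature}, arXiv:2602.15728.

\smallskip\noindent[DRS2012] B. Durand, A. Romashchenko, A. Shen, \emph{Fixed-point tile sets and their applications}, J. Comput. System Sci. 78 (2012), arXiv:0910.2415, section 9.2.

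\smallskip\noindent[GL1980] M. Gromov, H. B. Lawson, \emph{Spin and scalar curvature in the presence of a fundamental group I}, Ann. of Math. 111 (1980), 209--230.

\smallskip\noindent[Gr2018] M. Gromov, \emph{Metric inequalities with scalar curvature}, Geom. Funct. Anal. 28 (2018), 645--726.

\smallskip\noindent[Gr2022] M. Gromov, \emph{Curvature, Kolmogorov diameter, Hilbert rational designs and overtwisted immersions}, arXiv:2210.13256.

\smallskip\noindent[Gr2025] M. Gromov, \emph{Lectures on immersions with controlled curvatures}, arXiv:2511.01796.

\smallskip\noindent[H1959] M. Hirsch, \emph{Immersions of manifolds}, Trans. Amer. Math. Soc. 93 (1959), 242--276.

\smallskip\noindent[Ka1977] H. Karcher, \emph{Riemannian center of mass and mollifier smoothing}, Comm. Pure Appl. Math. 30 (1977), 509--541.

\smallskip\noindent[Ku1955] N. Kuiper, \emph{On $C^1$-isometric imbeddings I}, Indag. Math. 17 (1955), 545--556.

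\smallskip\noindent[LL1986] J.-M. Lasry, P.-L. Lions, \emph{A remark on regularization in Hilbert spaces}, Israel J. Math. 55 (1986), 257--266.

\smallskip\noindent[N1954] J. Nash, \emph{$C^1$ isometric imbeddings}, Ann. of Math. 60 (1954), 383--396.

\smallskip\noindent[Pet2023] A. Petrunin, \emph{Gromov's tori are optimal}, arXiv:2304.00886.

\smallskip\noindent[V2018] R. Vershynin, \emph{High-Dimensional Probability}, Cambridge University Press, 2018.

\smallskip\noindent[WD2005] J. Wallner, N. Dyn, \emph{Convergence and $C^1$ analysis of subdivision schemes on manifolds by proximity}, Comput. Aided Geom. Design 22 (2005), 593--622.

\end{document}
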